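\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{reduction}[theorem]{Reduction}

\newcommand{\Out}{\mathit{Out}}
\newcommand{\Pre}{\mathit{Pre}}
\newcommand{\Win}{\mathit{Win}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\cnt}{\mathit{cnt}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\wt}[1]{\lVert #1\rVert}
\newcommand{\Buchi}[1]{\textrm{B\"uchi}(#1)}
\newcommand{\Offer}{\texttt{Offer}}
\newcommand{\Build}{\texttt{Build}}
\newcommand{\Gate}{\texttt{NewGate}}
\newcommand{\runin}[1]{\smallskip\noindent\emph{#1}}
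\DontPrintSemicolon
\SetKwProg{Proc}{Procedure}{}{}

\title{Nearly Quadratic Algorithms for GR(1) and Muller Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two-player games on graphs with $n$ vertices and $m$ edges.
Chatterjee, Dvo\v{r}\'ak, Henzinger, and Loitzenbauer solved games with a
conjunction of $k$ B\"uchi objectives in $O(k\cdot n^2)$ time, and GR(1) games
with $k_1$ assumptions and $k_2$ guarantees in
$O(k_1\cdot k_2\cdot n^{2.5})$ time. We show that the quadratic dependence on
$n$ extends, up to logarithmic factors, to every fixed $\omega$-regular
objective. First, we solve GR(1) games deterministically in
$O(k_1\cdot k_2\cdot n^2\log(2m/n))$ time. This improves the $n^{2.5}$ bound,
and it improves the $O(k_1\cdot k_2\cdot n\cdot m)$ bound whenever
$m=\omega(n)$. Second, we solve games with a Muller objective whose Zielonka
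tree has $z$ nodes and constant depth in $z\cdot n^2\cdot\log^{O(1)}n$ time.
In particular, parity games with a fixed number $d$ of priorities take
$O(n^2\log^{\lfloor d/2\rfloor}n)$ time, whereas for $d\ge4$ the known bounds
on dense graphs were at least cubic. Finally, we give a reduction from
quantified circuit evaluation that accounts for the product $k_1\cdot k_2$.
\end{abstract}

\section{Introduction}

\noindent\emph{Games on graphs.}
In a game on a graph two players move a token along the edges forever, and the
owner of the current vertex chooses the next edge. Such games model a reactive
system, player~1, that has to meet a specification in every environment,
player~2. The running time of an algorithm depends on the number $n$ of
vertices, the number $m$ of edges, and the objective. This paper is about
removing the dependence on $m$, which matters most for \emph{dense} graphs,
where $m=\Theta(n^2)$.

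\runin{Objectives.}
A \emph{B\"uchi} objective asks for infinitely many visits to a target set, and
a \emph{generalized B\"uchi} objective asks for this for each of $k$ target
sets. A \emph{GR(1)} objective~\cite{PPS06} states that if each of $k_1$
assumption sets is visited infinitely often, then so is each of $k_2$ guarantee
sets. The case $k_1=k_2=1$ is equivalent to a \emph{parity} objective with
three priorities. All of these are \emph{Muller} objectives, for which the
winner depends only on the vertices that occur infinitely often. The structure
of a Muller objective is described by its \emph{Zielonka
tree}~\cite{Zie98,DJW97}.

\runin{Basic problem and previous algorithms.}
The problem is to compute the \emph{winning set}, which consists of the
vertices from which player~1 can enforce her objective. Chatterjee and
Henzinger~\cite{CH14} did this in $O(n^2)$ time for B\"uchi objectives.
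Chatterjee, Dvo\v{r}\'ak, Henzinger, and Loitzenbauer~\cite{CDHL16} obtained
$O(k\cdot n^2)$ for generalized B\"uchi objectives, together with a matching
conditional lower bound for combinatorial algorithms. Beyond this class the
known bounds are larger. For GR(1) games they are
$O(k_1\cdot k_2\cdot n\cdot m)$~\cite{JP06} and
$O(k_1\cdot k_2\cdot n^{2.5})$~\cite{CDHL16}. For three priorities they are
$O(n\cdot m)$~\cite{Jur00} and $O(n^{2.5})$~\cite{CHL17}.\footnote{The
preprint~\cite{Kle14} claims $O(n^2)$ for three priorities, but its algorithm
is incorrect. Let the objective be to visit $\{a,b\}$ infinitely often and $r$
finitely often, let the edges be $(a,a)$, $(b,b)$, $(b,r)$, $(r,a)$, and let
the opponent own $b$. Every play satisfies the objective, yet the algorithm
returns the winning set $\{a,r\}$.}

For any fixed number of priorities, algorithms that followed the
quasi-polynomial algorithm of Calude et al.~\cite{CJKLS17} take
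$n\cdot m\cdot\log^{O(1)}n$ time~\cite{JL17,FJSSW17}. They are based on
universal trees~\cite{CDFJLP19}, which Hausmann, Jurdzi\'nski, and
Piterman~\cite{HJP26} recently combined with Zielonka trees to solve Streett
and Emerson--Lei games. All these bounds contain the factor $n\cdot m$.
Polynomial-time algorithms for parity games with arbitrarily many priorities
were announced in 2026. Their exponents are large, for example
$O(m+n^{40}(d+1))$ for $d$ priorities~\cite{Com26}, so they do not affect the
cases considered here.

\runin{Our results.}
All our algorithms are deterministic.
\begin{itemize}
\item \emph{GR(1) objectives.} We compute the winning set in
$O(k_1\cdot k_2\cdot n^2\log(2m/n))$ time (Corollary~\ref{cor:gr1}). This is
never worse than the bound of~\cite{JP06}, and it improves the bound
of~\cite{CDHL16} by a factor of at least $\Omega(\sqrt n/\log n)$.

\item \emph{Muller objectives.} Suppose that the Zielonka tree has $z$ nodes
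and that at most $\delta\ge1$ nodes on any root-to-leaf path belong to
player~2. We compute the winning set in time
\[
 O\left(z\cdot n^2\cdot\log\frac{2m}{n}\cdot
 \binom{\lfloor\log n\rfloor+\delta+1}{\delta-1}\right)
\]
(Theorem~\ref{thm:main}). GR(1) objectives have $z=O(k_1\cdot k_2)$ and
$\delta=1$. For parity games with a fixed number $d$ of priorities the bound is
$O(n^2\log^{\lfloor d/2\rfloor}n)$.

\item \emph{The product $k_1\cdot k_2$.} An algorithm for GR(1) games with
running time $(k_1\cdot k_2)^{1-\varepsilon}\poly(n)$ would beat exhaustive
search by an exponential factor for statements $\exists x\,\forall y\,C(x,y)$,
where $C$ is an arbitrary Boolean circuit and $x$ and $y$ have the same length
(Theorem~\ref{thm:lower}).
\end{itemize}
We do not remove the factor $\log(2m/n)$. Thus for generalized B\"uchi
objectives the $O(k\cdot n^2)$ bound of~\cite{CDHL16} remains better than ours
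on dense graphs. We also do not improve the dependence on $n$ when $m=O(n)$.

\runin{Implications.}
Every fixed $\omega$-regular objective can be solved in $n^2\log^{O(1)}n$ time,
and the same holds for model checking a fixed formula of the modal
$\mu$-calculus. On dense graphs this is nearly linear in the size of the input.
For GR(1) games in which $k_1$ or $k_2$ is constant, our algorithm matches the
conditional lower bound of~\cite{CDHL16} up to lower-order factors.

\runin{Technique and related work.}
A universal tree turns the nested fixed point that describes the winning set
into a single greatest fixed point. We use the halving recursion of
Jurdzi\'nski and Lazi\'c~\cite{JL17} for this; see \cite{HS21,ANP21} for
general nested fixed points and \cite{HJP26} for Zielonka trees. For a GR(1)
objective with constant $k_1$ and $k_2$, the recursion has $O(n/2^i)$ calls of
level $i$, and such a call only has to add fewer than $2^i$ vertices to the set
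it starts from. The usual evaluation spends $O(m)$ time on each call. We show
that a call of level $i$ needs only $O(2^i\cdot n)$ edges \emph{during the
entire computation}, although its starting set keeps changing. Each level then
costs $O(n^2)$.

Our rule for selecting these edges is adapted from the hierarchical graph
decomposition of \cite{HKW99,CH14,CHL17,CDHL16}. In those game algorithms the
sparse graphs are taken from the current game graph, and each search for a
dominion starts afresh. Here every call has its own sparse graph, which is
defined relative to the starting set of the call and is never rebuilt. Bounding
the number of neighbors in ranges of size $2^i$ also appears in the incremental
topological ordering algorithm of Bender, Fineman, Gilbert, and
Tarjan~\cite{BFGT16}. The new ingredient is Theorem~\ref{thm:gates}, which
makes this sparsification work inside a greatest fixed point.

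\runin{Outline.}
Section~\ref{sec:prelim} contains the definitions and the facts about games
that we need. Section~\ref{sec:gates} gives an algorithm for certain systems of
set constraints, and Section~\ref{sec:games} uses it to solve games.
Section~\ref{sec:lower} discusses lower bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Definitions for Games on Graphs}

\noindent\emph{Game graphs.}
A game graph is a directed graph $(V,E)$ whose vertices are partitioned into
the set $V_1$ of player~1 and the set $V_2$ of player~2. We write $\Out(v)$ for
the set of successors of $v$ and assume that it is non-empty. With $n=|V|$ and
$m=|E|$ we therefore have $n\le m\le n^2$. Logarithms are to base~2, and
running times refer to the word RAM.

\runin{Predecessors and weights.}
Player~1 can force the token into $X\subseteq V$ in one move from the set
\[
 \Pre(X)=\{v\in V_1\mid \Out(v)\cap X\ne\emptyset\}\cup
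         \{v\in V_2\mid \Out(v)\subseteq X\}.
\]
The \emph{weight} of $X$ is $\wt X=|X|+|\Pre(X)|$. We have $\wt\emptyset=0$ and
$\wt V=2n$, and for $X\subseteq Y$
\begin{equation}\label{eq:weight}
 \wt Y-\wt X=|Y\setminus X|+|\Pre(Y)\setminus\Pre(X)|.
\end{equation}

\runin{Plays, strategies, and objectives.}
A play $\rho$ is an infinite path, and $\Inf(\rho)$ is the set of vertices that
it visits infinitely often. A strategy of a player chooses a successor for
every finite path that ends in one of that player's vertices. An objective is
the set of plays won by player~1; all other plays are won by player~2.
Throughout, $\psi$ is a Muller objective, that is, membership of $\rho$ in
$\psi$ depends only on $\Inf(\rho)$. The objective $\Buchi{U}$ consists of the
plays with $\Inf(\rho)\cap U\neq\emptyset$. A GR(1) objective has the form
$\bigwedge_{j=1}^{k_1}\Buchi{L_j}\rightarrow
\bigwedge_{\ell=1}^{k_2}\Buchi{U_\ell}$ with $k_1,k_2\ge1$.

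\runin{Winning sets.}
For $A,T\subseteq V$, let $\psi(A,T)$ be the set of plays that
\begin{enumerate}
\item[(i)] visit $T$ and are in $A$ at all times before the first such visit, or
\item[(ii)] stay in $A$ forever and belong to $\psi$.
\end{enumerate}
Let $\Win(A,T)$ be the set of vertices from which player~1 has a strategy that
enforces $\psi(A,T)$. From every other vertex player~2 can enforce the
complement, because games with Borel objectives are determined~\cite{Mar75}.
Our task is to compute the winning set $W_1=\Win(V,\emptyset)$.

\begin{lemma}\label{lem:basic}
Let $W=\Win(A,T)$.
\begin{enumerate}
\item $W$ is monotone in $A$ and in $T$, and $T\subseteq W\subseteq A\cup T$.
\item $\Win(A,W)=W$ and $A\cap\Pre(W)\subseteq W$.
\item $W\setminus T\subseteq\Pre(W)$ and $\Win(A\cap W,T)=W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~1 holds by definition. For part~2, player~1 switches to a winning strategy
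for $\psi(A,T)$ when the play enters $W$. This is winning because $\psi$ does
not depend on finite prefixes. Moreover,
$A\cap\Pre(W)\subseteq\Win(A,W)$. For part~3, consider a play that follows a
winning strategy. As long as $T$ has not been visited, the remainder of the
strategy is winning from the next vertex, so the next vertex lies in $W$. Both
claims follow.
\end{proof}

\subsection{Objective Trees and Dominions}

\noindent\emph{Objective trees.}
We use the following variant of Zielonka trees. An \emph{objective tree} for
$\psi$ is a rooted tree in which each node $s$ is owned by a player and carries
a set $A_s\subseteq V$. The root carries $V$, each child $t$ of $s$ has
$A_t\subseteq A_s$, and
\begin{equation}\label{eq:tree}
\parbox{0.84\textwidth}{the owner of $s$ wins every play $\rho$ such that
$\Inf(\rho)\subseteq A_s$ and $\Inf(\rho)\not\subseteq A_t$ for all children
$t$ of $s$.}
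\end{equation}
Examples are given in Section~\ref{sec:apps}.

\runin{Dominions.}
A set $D$ is an \emph{$(s,T)$-dominion} if $\Win(A_s\cap D,T)=D$. In that case
$T\subseteq D\subseteq A_s\cup T$. Lemma~\ref{lem:basic} gives two facts.
\begin{enumerate}
\item[(D1)] For every $A\subseteq A_s$ the set $\Win(A,T)$ is an
$(s,T)$-dominion. In particular, so is $T=\Win(\emptyset,T)$.
\item[(D2)] If $D$ is an $(s,T)$-dominion and $T\subseteq T'\subseteq D$, then
$D$ is an $(s,T')$-dominion.
\end{enumerate}
The next two lemmas are the decomposition arguments of Zielonka~\cite{Zie98}.
We prove them in the form in which we use them.

\begin{lemma}\label{lem:one}
Let $s$ be a node of player~1, let $T\subseteq D\subseteq V$, and let
$T_t=T\cup(D\setminus A_t)$ for each child $t$ of $s$.
\begin{enumerate}
\item If $D\setminus T\subseteq A_s\cap\Pre(D)$ and $D\subseteq\Win(A_t,T_t)$
for all children $t$, then $D\subseteq\Win(A_s,T)$.
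\item If $D$ is an $(s,T)$-dominion, then
$D\setminus T\subseteq A_s\cap\Pre(D)$, and $D$ is a $(t,T_t)$-dominion for all
children $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part~1, player~1 starts in $D$ and goes through the children of $s$
cyclically. While $t$ is the current child, she follows a winning strategy for
$\psi(A_t,T_t)$ until the play is at a vertex $v\in T_t$. If $v\in T$, she has
won. Otherwise $v\in D\setminus T$ and $v\notin A_t$. She then forces the next
vertex into $D$ and continues there with the next child. If $s$ is a leaf, she
forces the token into $D$ in every move until $T$ is visited. The play stays in
$A_s$ until it visits $T$. If it never does, then either one child remains
current forever, or the play is outside each $A_t$ infinitely often. In the
first case a suffix of the play belongs to $\psi$, and in the second case
\eqref{eq:tree} applies. In both cases the play belongs to $\psi$.

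In part~2 the first claim follows from parts~1 and~3 of Lemma~\ref{lem:basic}.
Since $T\subseteq T_t$ and $D\setminus T_t\subseteq A_t$, we have
$\psi(A_s\cap D,T)\subseteq\psi(A_t\cap D,T_t)$. Hence
$D\subseteq\Win(A_t\cap D,T_t)\subseteq D$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $s$ be a node of player~2 and let $D\ne T$ be an $(s,T)$-dominion. Then
$D\setminus T$ contains a vertex of $\Pre(T)$, or $\Win(A_t\cap D,T)\ne T$ for
some child $t$ of $s$.
\end{lemma}

\begin{proof}
Suppose that neither holds. We show that player~2 can violate
$\psi(A_s\cap D,T)$ from $D\setminus T$, which is a contradiction. By
determinacy, for each child $t$ he has a strategy $\pi_t$ with the following
property from every vertex outside $T$: the play either reaches a vertex
outside $(A_t\cap D)\cup T$ before visiting $T$, or it stays in
$(A_t\cap D)\setminus T$ forever and violates $\psi$.

Player~2 goes through the children cyclically. While $t$ is the current child,
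he follows $\pi_t$ until the play is at a vertex
$v\notin(A_t\cap D)\cup T$. If $v\notin D$, he has won. Otherwise
$v\in D\setminus T$ and $v\notin A_t$. Since $v\notin\Pre(T)$, he can keep the
next vertex outside $T$, and he continues there with the next child. If $s$ is
a leaf, he avoids $T$ in every move as long as the play is in $D$. A play that
never leaves $D$ stays in $D\setminus T\subseteq A_s$. It either follows one
strategy $\pi_t$ from some point on, or it is outside each $A_t$ infinitely
often. It violates $\psi$ in both cases, in the second by~\eqref{eq:tree}.
\end{proof}

\section{Algorithms for Gate Systems}\label{sec:gates}

In this section we consider systems of monotone constraints on subsets of $V$.
The applications of $\Pre$, which we call gates, are arranged in a tree. A gate
is evaluated using only the edges that are stored at its parent.

\runin{Gate systems.}
A \emph{gate system} consists of variables that range over subsets of $V$, one
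constraint for each variable, and a rooted tree of \emph{gates}. Each gate $g$
has an integer \emph{capacity} $c(g)\ge1$, an input variable $P_g$, and an
output variable $Q_g$. The root gate $r$ has $c(r)\ge n$ and the constraints
$P_r=Q_r=\emptyset$. A gate $h$ with parent $g$ has the constraints
\[
 P_h\subseteq P_g\cup\varphi_h \qquad\text{and}\qquad Q_h\subseteq\Pre(P_h).
\]
Every remaining variable $X$ has a constraint $X\subseteq\varphi_X$. Here
$\varphi_h$ and $\varphi_X$ are expressions formed from variables and constant
sets with $\cup$ and $\cap$. Cyclic dependencies are allowed. We call the
constraints on the variables $P_h$ and $X$ \emph{Boolean}. The \emph{size}
$\sigma$ of the system is the number of variables plus the total length of the
expressions. Each gate counts as an ancestor and as a descendant of itself.

\runin{Balanced solutions.}
A \emph{solution} is an assignment that satisfies all constraints. It is
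\emph{balanced} if $Q_h=\Pre(P_h)$ for every gate $h$ and
\begin{equation}\label{eq:balanced}
 P_f\subseteq P_h\quad\text{and}\quad \wt{P_h}-\wt{P_f}\le c(f)
 \qquad\text{for every gate $f$ and every descendant $h$ of $f$.}
\end{equation}
One solution \emph{contains} another if it assigns a superset to every
variable.

\begin{theorem}\label{thm:gates}
Given a gate system of size $\sigma$, a solution that contains all balanced
solutions can be computed in time
\[
 O\Bigl(m+n\cdot\sigma+\sum_{h\ne r}
 \min\{m,\;n\cdot c(\mathrm{parent}(h))\}\Bigr).
\]
\end{theorem}

\subsection{Basic Algorithm}

The greatest solution can be computed by the standard propagation with
counters, as for attractors~\cite{Bee80,Imm81}. All variables other than $P_r$
and $Q_r$ start at $V$, and a vertex is deleted from a variable when it violates
the constraint of that variable. A vertex of $V_2$ leaves $Q_h$ as soon as one
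of its successors has left $P_h$. A vertex of $V_1$ leaves $Q_h$ when the
number of its successors in $P_h$ drops to zero. This takes $O(m)$ time for
each gate.

\subsection{Our Improved Algorithm}

Many edges are irrelevant below a gate $g$. An edge $(u,w)$ with $u\in V_2$ is
irrelevant while $w\in P_g$, since then $w$ lies in the input of every
descendant of $g$. An edge $(u,w)$ with $u\in V_1$ is irrelevant while
$u\in Q_g$, since then $u$ may stay in the output of every descendant.
Accordingly, we say that $(u,w)$ is \emph{opened} at $g\neq r$
\begin{itemize}
\item when $w$ is deleted from $P_g$, if $u\in V_2$, and
\item when $u$ is deleted from $Q_g$, if $u\in V_1$.
\end{itemize}
Algorithm~\ref{alg:gates} stores opened edges in a set $E_g$. It keeps at most
$c(g)$ edges that leave any one vertex of $V_2$, and at most $c(g)$ edges that
lead from $V_1$ to any one vertex. Further edges that are offered to $g$ are
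\emph{dropped} for good. We will see that no balanced solution depends on a
dropped edge. A \emph{request} $(v,X)$ asks for the deletion of $v$ from $X$.

\begin{algorithm}[t]
\caption{Solving a Gate System}\label{alg:gates}
\KwIn{Game graph and gate system with root gate $r$}
\KwOut{A solution that contains all balanced solutions}
\BlankLine
set $P_r$ and $Q_r$ to $\emptyset$ and all other variables to $V$\;
$E_r\gets E$; $E_h\gets\emptyset$ for all $h\ne r$\;
$\cnt_h(v)\gets|\Out(v)|$ for all children $h$ of $r$ and all $v\in V_1$\;
request $(v,X)$ for each Boolean constraint $X\subseteq\varphi$ and each
$v\notin\varphi$\label{l:init}\;
\While{some request $(v,X)$ has $v\in X$}{
  delete $v$ from $X$\;
  request $(v,X')$ for each Boolean constraint $X'\subseteq\varphi$ where
  $\varphi$ has just lost $v$\label{l:bool}\;
  \If{$X=P_h$ for a gate $h$ with parent $g$}{
    \ForEach{$(u,v)\in E_g$}{
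      \eIf{$u\in V_2$}{
        request $(u,Q_h)$; $\Offer(u,v,h)$\label{l:and}\;
      }{
        $\cnt_h(u)\gets\cnt_h(u)-1$\label{l:dec}\;
        \lIf{$\cnt_h(u)=0$}{request $(u,Q_h)$\label{l:or}}
      }
    }
  }
  \If{$v\in V_1$ and $X=Q_h$ for a gate $h$ with parent $g$}{
    \lForEach{$(v,w)\in E_g$}{$\Offer(v,w,h)$}
    \ForEach{child $h'$ of $h$}{
      $\cnt_{h'}(v)\gets|\{w\in P_{h'}\mid(v,w)\in E_h\}|$\label{l:set}\;
      \lIf{$\cnt_{h'}(v)=0$}{request $(v,Q_{h'})$\label{l:orinit}}
    }
  }
}
\Return the current values of the variables\;
\BlankLine
\Proc{$\Offer(u,w,h)$}{
  \uIf{$u\in V_1$}{
    \lIf{fewer than $c(h)$ edges of $E_h$ lead from $V_1$ to $w$}{add $(u,w)$ to $E_h$}
  }
  \uElseIf{fewer than $c(h)$ edges of $E_h$ leave $u$}{add $(u,w)$ to $E_h$\;}
  \Else{request $(u,Q_{h'})$ for all descendants $h'$ of $h$\label{l:block}\;}
}
\end{algorithm}

\begin{lemma}\label{lem:inv}
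Let $h$ be a gate with parent $g$. After each iteration of the while loop the
following hold.
\begin{enumerate}
\item $P_g\subseteq P_h$.
\item The counter $\cnt_h(u)$ is defined exactly for $u\in V_1\setminus Q_g$,
and it equals $|\{w\in P_h\mid(u,w)\in E_g\}|$.
\item Every edge that has been opened at $h$ is in $E_h$ or has been dropped at
an ancestor of $h$.
\end{enumerate}
Moreover, if $g\neq r$, then an edge is opened at $h$ only after it has been
opened at $g$.
\end{lemma}

\begin{proof}
A request $(v,P_h)$ is only issued when $v\notin P_g\cup\varphi_h$, which gives
part~1. Let $u\in V_1$. If $g\ne r$, the edges that leave $u$ can enter $E_g$
only in the iteration that deletes $u$ from $Q_g$, and the same iteration then
sets $\cnt_h(u)$ in line~\ref{l:set}. If $g=r$, the counter is set at the
start. Afterwards line~\ref{l:dec} keeps it correct. This gives part~2.

A request $(u,Q_h)$ with $u\in V_1$ is only issued when $\cnt_h(u)$ is defined,
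hence when $u\notin Q_g$. Together with part~1 this proves the last statement.
Part~3 follows by induction on the depth of $h$. When an edge is opened at $h$,
it is in $E_g$ or has been dropped at an ancestor of $g$. In the former case it
is offered to $h$, and so it is added to $E_h$ or dropped at $h$.
\end{proof}

The following three propositions prove Theorem~\ref{thm:gates}.

\begin{proposition}[Soundness of Algorithm~\ref{alg:gates}]
The returned assignment is a solution.
\end{proposition}

\begin{proof}
The Boolean constraints hold by lines~\ref{l:init} and~\ref{l:bool}. We show
$Q_h\subseteq\Pre(P_h)$ by induction on the depth of $h$. This is clear for the
root, so let $h$ have parent $g$.

Let $u\in V_2$ have a successor $w\notin P_h$. By Lemma~\ref{lem:inv}, when $w$
was deleted from $P_h$, the edge $(u,w)$ was in $E_g$ or had been dropped at an
ancestor of $g$. Thus $(u,Q_h)$ was requested in line~\ref{l:and} or in
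line~\ref{l:block}, and $u\notin Q_h$.

Now let $u\in V_1\cap Q_h$. If $u\in Q_g$, then by induction $u$ has a
successor in $P_g\subseteq P_h$. Otherwise $\cnt_h(u)$ is defined. It is
positive, since $(u,Q_h)$ was never requested. So again $u$ has a successor in
$P_h$.
\end{proof}

\begin{proposition}[Completeness of Algorithm~\ref{alg:gates}]
The returned assignment contains every balanced solution.
\end{proposition}

\begin{proof}
Fix a balanced solution and write $X^*$ for the value it gives to $X$. We show
by induction over the requests that no request $(v,X)$ has $v\in X^*$. When a
request is issued we may therefore assume that $X^*\subseteq X$ for all
variables $X$. There are four kinds of requests.

\emph{Lines~\ref{l:init} and~\ref{l:bool}.} The vertex is missing from the
current value of $\varphi$. By monotonicity it is also missing from the value
of $\varphi$ in the balanced solution.

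\emph{Line~\ref{l:and}.} The vertex $u\in V_2$ has a successor outside
$P_h\supseteq P_h^*$, so $u\notin\Pre(P_h^*)=Q_h^*$.

\emph{Line~\ref{l:block}.} More than $c(h)$ distinct edges that leave
$u\in V_2$ have been opened at $h$. Hence $u$ has more than $c(h)$ successors
outside $P_h^*$. If $u\in Q_{h'}^*$ for a descendant $h'$ of $h$, then all
these successors lie in $P_{h'}^*\setminus P_h^*$. This contradicts
\eqref{eq:weight} and~\eqref{eq:balanced}.

\emph{Lines~\ref{l:or} and~\ref{l:orinit}.} In both lines the request is of the
form $(u,Q_h)$ with $u\in V_1$ and $\cnt_h(u)=0$. Let $g$ be the parent of $h$
and suppose that $u\in Q_h^*$. Then $u$ has a successor
$w\in P_h^*\subseteq P_h$. Since the counter is zero, $(u,w)\notin E_g$, and in
particular $g\ne r$. Since the counter is defined, the edge has been opened at
$g$. So it was dropped at some ancestor $f$ of $g$. At that time more than
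$c(f)$ distinct edges from $V_1$ to $w$ had been opened at $f$. Their tails lie
outside $Q_f\supseteq Q_f^*=\Pre(P_f^*)$. They lie in $\Pre(P_h^*)$, because
they belong to $V_1$ and have the successor $w\in P_h^*$. Thus
$|\Pre(P_h^*)\setminus\Pre(P_f^*)|>c(f)$, which again contradicts
\eqref{eq:weight} and~\eqref{eq:balanced}.
\end{proof}

\begin{proposition}[Runtime of Algorithm~\ref{alg:gates}]
The algorithm can be implemented to run in the time stated in
Theorem~\ref{thm:gates}.
\end{proposition}

\begin{proof}
Requests are kept in a queue, and a request $(v,X)$ with $v\notin X$ is
discarded in constant time. For each vertex and each subexpression of a Boolean
constraint we store whether the vertex belongs to its current value. Each of
these bits changes at most once, so lines~\ref{l:init} and~\ref{l:bool} take
$O(n\cdot\sigma)$ time in total.

Each set $E_g$ is stored as adjacency lists in both directions, together with
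the two counts per vertex that $\Offer$ tests. Edges are never removed from
$E_g$. The capacity rule gives $|E_g|\le\min\{m,2n\cdot c(g)\}$, and this also
holds for the root because $c(r)\ge n$. Consider a gate $h$ with parent $g$.
An edge of $E_g$ is scanned on behalf of $h$ at most three times: when its head
is deleted from $P_h$, when its tail is deleted from $Q_h$, and when the
counter $\cnt_h$ of its tail is set. Apart from line~\ref{l:block}, the gate
$h$ therefore costs $O(n+|E_g|)$ time.

For line~\ref{l:block} we traverse the subtree of $h$, mark each visited gate
for $u$, and skip the subtrees of gates that are already marked for $u$. This
costs $O(n)$ per gate and $O(1)$ per call of $\Offer$.
\end{proof}

\section{Algorithms for GR(1) and Muller Games}\label{sec:games}

We now express the winning set by a gate system in which most capacities are
small. Let $I=\lfloor\log n\rfloor+2$, so that $2n<2^I\le4n$.

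\begin{theorem}\label{thm:main}
Let a game graph and an objective tree with $z$ nodes be given, and let each
root-to-leaf path contain at most $\delta\ge1$ nodes of player~2. Then
Algorithm~\ref{alg:game} computes the winning set of player~1 in time
\[
 O\left(z\cdot n^2\cdot\log\frac{2m}{n}\cdot\binom{I+\delta-1}{\delta-1}\right).
\]
\end{theorem}

\subsection{Our Algorithm for Objective Trees}

The operation $\Gate(g,\varphi,c)$ creates and returns a child $h$ of the gate
$g$ with capacity $c$ and $\varphi_h=\varphi$. The procedure $\Build(s,g,i)$
takes a node $s$ of the objective tree, a gate $g$ of capacity $2^i$, and the
\emph{level} $i$. It only creates variables, gates, and constraints, and it
returns a variable. This variable is meant to lie inside $\Win(A_s,P_g)$ and to
be able to take the value of any $(s,P_g)$-dominion whose weight exceeds
$\wt{P_g}$ by less than $2^i$.

At a node of player~1 the constraints are the conditions of
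Lemma~\ref{lem:one}. At a node of player~2 a dominion is obtained by repeating
the steps of Lemma~\ref{lem:two}. We single out the step at which the added
weight reaches $2^{i-1}$. The steps before it add weight less than $2^{i-1}$,
and so do the steps after it. Both parts are handled at level $i-1$. In the
pseudocode, $t$ ranges over the children of $s$. An empty intersection is $V$
and an empty union is $\emptyset$.

\begin{algorithm}[t]
\caption{Games with an Objective Tree}\label{alg:game}
\KwIn{Game graph and objective tree with root $s_0$}
\KwOut{Winning set of player~1}
\BlankLine
create a root gate $r$ with capacity $2^I$\;
$Z\gets\Build(s_0,r,I)$\;
run Algorithm~\ref{alg:gates} on the resulting gate system\;
\Return the value of $Z$\;
\BlankLine
\Proc{$\Build(s,g,i)$}{
  \lIf{$i=0$}{\Return $P_g$}
  \eIf{$s$ is owned by player~1}{
    create a variable $X$; $f\gets\Gate(g,X,1)$\;
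    \ForEach{child $t$ of $s$}{
      $g_t\gets\Gate(g,X\cap(V\setminus A_t),2^i)$; $X_t\gets\Build(t,g_t,i)$\;
    }
    add the constraint
    $X\subseteq\bigl(P_g\cup(A_s\cap Q_f)\bigr)\cap\bigcap_t X_t$\;
    \Return $X$\;
  }{
    $h_1\gets\Gate(g,\emptyset,2^{i-1})$; $Y\gets\Build(s,h_1,i-1)$\;
    $h_2\gets\Gate(g,Y,2^i)$\;
    \lForEach{child $t$ of $s$}{$X_t\gets\Build(t,h_2,i)$}
    $h_3\gets\Gate\bigl(g,\,Y\cup(A_s\cap Q_{h_2})\cup\bigcup_t X_t,\,2^{i-1}\bigr)$\;
    \Return $\Build(s,h_3,i-1)$\;
  }
}
\end{algorithm}

\begin{proposition}[Soundness of Algorithm~\ref{alg:game}]\label{prop:sound}
In every solution, the variable returned by a call $\Build(s,g,i)$ is a subset
of $\Win(A_s,P_g)$. In particular, the algorithm returns a subset of $W_1$.
\end{proposition}

\begin{proof}
We use induction over the recursion and write $T$ for the value of $P_g$. The
case $i=0$ is clear.

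Let $s$ be a node of player~1. Put $D=T\cup X$ and
$T_t=T\cup(D\setminus A_t)$. We have $P_f\subseteq D$, so the constraint on $X$
gives $D\setminus T\subseteq A_s\cap\Pre(D)$. For each child $t$ we have
$P_{g_t}\subseteq T_t$, so by induction
$X\subseteq X_t\subseteq\Win(A_t,T_t)$. Also
$T\subseteq T_t\subseteq\Win(A_t,T_t)$. Part~1 of Lemma~\ref{lem:one} gives
$X\subseteq D\subseteq\Win(A_s,T)$.

Let $s$ be a node of player~2 and put $W=\Win(A_s,T)$. We use parts~1 and~2 of
Lemma~\ref{lem:basic}. Since $P_{h_1}\subseteq T$, induction gives
$Y\subseteq W$, and hence $P_{h_2}\subseteq W$. It follows that
$A_s\cap Q_{h_2}\subseteq A_s\cap\Pre(W)\subseteq W$ and, by induction, that
$X_t\subseteq\Win(A_t,W)\subseteq\Win(A_s,W)=W$. Therefore
$P_{h_3}\subseteq W$, and by induction the returned variable is a subset of
$\Win(A_s,W)=W$.

The last claim holds because Algorithm~\ref{alg:gates} returns a solution and
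$\Win(A_{s_0},P_r)=W_1$.
\end{proof}

For completeness we construct a balanced solution. Note that the constraints
created during a call, including its recursive calls, mention only $P_g$ and
variables created during that call.

\begin{lemma}\label{lem:balanced}
Consider a call $\Build(s,g,i)$. Let $P_g$ have the value $T$, and let $D$ be
an $(s,T)$-dominion with $\wt D-\wt T<2^i$. Then the variables created during
the call can be given values such that
\begin{enumerate}
\item[(a)] all constraints created during the call hold, and the returned
variable has the value $D$,
\item[(b)] every created gate $h$ has $T\subseteq P_h\subseteq D$ and
$Q_h=\Pre(P_h)$, and
\item[(c)] condition~\eqref{eq:balanced} holds for every created gate and all
of its descendants.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction over the recursion. If $i=0$, then $D=T$
by~\eqref{eq:weight}, and there is nothing to assign. Let $i\ge1$. For each
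gate $h$ that the call creates directly, we choose $P_h$ between $T$ and $D$
and set $Q_h=\Pre(P_h)$. For each recursive call we name a dominion inside $D$
to which the induction hypothesis applies. Then (b) holds by induction. So
does (c): the proper descendants of a directly created gate $h$ are created in
the recursive calls that receive $h$, these calls have level $\log c(h)$, and
by (b) for these calls their inputs contain $P_h$ and exceed its weight by less
than $c(h)$. It remains to make the choices and to check (a).

\emph{Let $s$ be a node of player~1.} Set $X=P_f=D$ and
$P_{g_t}=T_t=T\cup(D\setminus A_t)$. By part~2 of Lemma~\ref{lem:one}, $D$ is a
$(t,T_t)$-dominion. Also $\wt D-\wt{T_t}\le\wt D-\wt T<2^i$. By induction we
obtain $X_t=D$ for all children $t$. The constraints on $P_f$ and $P_{g_t}$
hold by construction. The constraint on $X$ holds because
$D\setminus T\subseteq A_s\cap\Pre(D)$, again by part~2 of
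Lemma~\ref{lem:one}.

\emph{Let $s$ be a node of player~2.} Among the $(s,T)$-dominions
$T'\subseteq D$ with $\wt{T'}-\wt T<2^{i-1}$, choose one that is maximal with
respect to inclusion. It exists because $T$ is such a dominion. Define
\[
 D_t=\Win(A_t\cap D,T')\qquad\text{and}\qquad
 T''=T'\cup\bigl(D\cap\Pre(T')\bigr)\cup\bigcup_t D_t .
\]
By (D1), $D_t$ is a $(t,T')$-dominion. We have
$T'\subseteq D_t\subseteq T''\subseteq D$.

We claim that $T''$ is an $(s,T)$-dominion. Let $W=\Win(A_s\cap T'',T)$, which
is a subset of $T''$. By Lemma~\ref{lem:basic} we have
\begin{gather*}
 T'=\Win(A_s\cap T',T)\subseteq W,\qquad
 D_t=\Win(A_t\cap D_t,T')\subseteq\Win(A_s\cap T'',W)=W,\\
 \bigl(D\cap\Pre(T')\bigr)\setminus T\subseteq A_s\cap T''\cap\Pre(W)\subseteq W .
\end{gather*}
Thus $W=T''$, as claimed.

Next we show $\wt D-\wt{T''}<2^{i-1}$. If $T'=D$, the difference is zero.
Otherwise we apply Lemma~\ref{lem:two} to $D$, which is an $(s,T')$-dominion by
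(D2), and obtain $T''\ne T'$. The maximality of $T'$ then gives
$\wt{T''}-\wt T\ge2^{i-1}$. The inequality follows from $\wt D-\wt T<2^i$.

Now set $P_{h_1}=T$, $P_{h_2}=T'$, and $P_{h_3}=T''$. We apply the induction
hypothesis to the $(s,T)$-dominion $T'$ at level $i-1$, to each
$(t,T')$-dominion $D_t$ at level $i$, and to the $(s,T'')$-dominion $D$ at
level $i-1$. This gives $Y=T'$ and $X_t=D_t$, and the returned variable has the
value $D$. The constraints on $P_{h_1}$ and $P_{h_2}$ clearly hold. The
constraint on $P_{h_3}$ holds because $Q_{h_2}=\Pre(T')$ and
$D\setminus T'\subseteq A_s$.
\end{proof}

\begin{proposition}[Completeness of Algorithm~\ref{alg:game}]\label{prop:complete}
The set returned by the algorithm contains $W_1$.
\end{proposition}

\begin{proof}
By (D1), $W_1$ is an $(s_0,\emptyset)$-dominion, and
$\wt{W_1}\le2n<2^I$. Lemma~\ref{lem:balanced} for the initial call gives a
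solution with $Z=W_1$. The root gate satisfies~\eqref{eq:balanced} as well,
since $P_r=\emptyset$ and $c(r)>2n$. So this solution is balanced, and by
Theorem~\ref{thm:gates} the computed solution contains it.
\end{proof}

\begin{proposition}[Runtime of Algorithm~\ref{alg:game}]\label{prop:time}
The algorithm runs in the time stated in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
The constant sets $A_s$ and $V\setminus A_s$ are stored once, in $O(z\cdot n)$
time. Consider a call $\Build(s,g,i)$ with $i\ge1$, where $s$ has $q$ children.
It directly creates $O(1+q)$ gates, all with a parent of capacity $2^i$, and
constraints of total length $O(1+q)$. As $m\ge n$, its contribution to the
bound of Theorem~\ref{thm:gates} is $O((1+q)\min\{m,2^i\cdot n\})$. The call
makes $q$ recursive calls of level $i$, and we charge the term for $q$ to them.
Thus every call of level $i$ costs $O(\min\{m,2^i\cdot n\})$.

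A call with node $s$ and level $i$ is reached from the initial call by
following the path from $s_0$ to $s$ and lowering the level $I-i$ times. The
level is lowered only at nodes of player~2, and the path has at most $\delta$
of them. There are at most $\binom{I-i+\delta-1}{\delta-1}$ ways to distribute
the $I-i$ decrements among these nodes. Each decrement enters one of two
recursive calls. Hence there are at most
$2^{I-i}\binom{I+\delta-1}{\delta-1}$ calls with node $s$ and level $i$.
Finally,
\[
 \sum_{i=0}^{I}2^{I-i}\min\{m,2^i\cdot n\}
 \le 4n\sum_{i\ge0}\min\{m/2^i,n\}
 \le 4n^2\bigl(\log(m/n)+3\bigr).
\]
Summing over the $z$ nodes gives the bound.
\end{proof}

Propositions~\ref{prop:sound}, \ref{prop:complete}, and~\ref{prop:time}
together prove Theorem~\ref{thm:main}.

\subsection{GR(1), Parity, and \texorpdfstring{$\omega$}{omega}-Regular Objectives}\label{sec:apps}

\begin{corollary}\label{cor:gr1}
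The winning set of a GR(1) game can be computed in
$O(k_1\cdot k_2\cdot n^2\log(2m/n))$ time.
\end{corollary}

\begin{proof}
Let the root belong to player~1. For each $\ell\le k_2$ it has a child of
player~2 with the set $V\setminus U_\ell$. For each $j\le k_1$ this child has a
child of player~1 with the set $V\setminus(U_\ell\cup L_j)$. We
check~\eqref{eq:tree} for the three kinds of nodes. If $\Inf(\rho)$ meets every
$U_\ell$, then player~1 wins. If it avoids some $U_\ell$ and meets every $L_j$,
then player~2 wins. If it avoids some $L_j$, then player~1 wins. The tree has
$z=1+k_2+k_1k_2$ and $\delta=1$, and its sets can be computed in $O(z\cdot n)$
time.
\end{proof}

In a parity game each vertex has a priority in $\{0,\dots,d-1\}$, and the
winner is determined by the parity of the largest priority in $\Inf(\rho)$.

\begin{corollary}\label{cor:parity}
For every fixed $d\ge2$, parity games with $d$ priorities can be solved in
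$O(n^2\cdot\log(2m/n)\cdot\log^{\lfloor d/2\rfloor-1}n)$ time.
\end{corollary}

\begin{proof}
Take a path with nodes $d-1,\dots,0$, starting at the root. Node $j$ carries
the vertices of priority at most $j$ and belongs to the player who wins with
largest priority $j$. This is an objective tree. One player owns
$\lfloor d/2\rfloor$ of its nodes. By determinacy we may let this player take
the role of player~2.
\end{proof}

\runin{Streett objectives.}
For $\bigwedge_{j=1}^k(\Buchi{L_j}\rightarrow\Buchi{U_j})$, start with a root
of player~1. A node $s$ of player~1 has one child for each index $j$ that has
not been used on the path to $s$. This child belongs to player~2 and carries
$A_s\setminus U_j$. Its only child belongs to player~1 and carries
$A_s\setminus(U_j\cup L_j)$. This is an objective tree with $z=O(k!)$ and
$\delta=k$, so the running time is
$O\bigl(k!\cdot n^2\log(2m/n)\binom{I+k-1}{k-1}\bigr)$.

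\runin{Muller and Emerson--Lei objectives.}
Let each vertex have a set of colors, and let the winner be determined by the
set of colors that occur infinitely often. The root of the Zielonka tree is
labeled with the set of all colors. The children of a node with label $C$ are
labeled with the maximal subsets of $C$ whose winner differs from that of $C$.
Give each node to the winner of its label, and let it carry the vertices all of
whose colors lie in the label. Condition~\eqref{eq:tree} holds, because a
subset of $C$ with a different winner is contained in a maximal one. Thus
Theorem~\ref{thm:main} applies to any given Zielonka tree.

\begin{corollary}
For every fixed $\omega$-regular language over a finite alphabet of vertex
labels, games with this objective can be solved in $n^2\log^{O(1)}n$ time. The
same bound holds for model checking a fixed formula of the modal $\mu$-calculus
on a transition system with $n$ states.
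\end{corollary}

\begin{proof}
Every $\omega$-regular language is recognized by a deterministic parity
automaton~\cite{Tho97}. The product of the game graph with this automaton is a
parity game with $O(n)$ vertices and $O(1)$ priorities. The model checking game
of a fixed formula is also such a parity game~\cite{EJS01}. In both cases
Corollary~\ref{cor:parity} applies.
\end{proof}

\section{Conditional Lower Bounds for GR(1) Games}\label{sec:lower}

Unless Boolean matrix multiplication has a truly subcubic combinatorial
algorithm, generalized B\"uchi games have no combinatorial algorithm with
running time $O((k\cdot n^2)^{1-\varepsilon})$ for any
$\varepsilon>0$~\cite{CDHL16}. A generalized B\"uchi objective is a GR(1)
objective with $k_1=1$ and $L_1=V$. Its complement is a GR(1) objective with
$k_2=1$ and $U_1=\emptyset$. So this lower bound matches
Corollary~\ref{cor:gr1} when one of $k_1$ and $k_2$ is constant.

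The authors of~\cite{CDHL16} asked for stronger lower bounds for GR(1) games.
We give a partial answer that concerns the product $k_1\cdot k_2$. Refutations
of the exponential time hypothesis and of its strong form have recently been
announced (see~\cite{Chu26}). We therefore reduce from a problem about
unrestricted circuits, and we state only the implication.

\begin{theorem}\label{thm:lower}
Suppose that GR(1) games can be solved in
$(k_1\cdot k_2)^{1-\varepsilon}\poly(n)$ time for some
$0<\varepsilon\le1/2$. Then for a Boolean circuit $C$ with $N$ inputs, split
evenly into $x$ and $y$, the statement $\exists x\,\forall y\;C(x,y)=1$ can be
decided in $2^{(1-\varepsilon)N}\poly(|C|)$ time.
\end{theorem}

By De Morgan's laws we may assume that $C$ is an acyclic graph of AND and OR
nodes over literals, with an output node $o$.

\begin{reduction}\label{red}
The vertices are the nodes and the literals of $C$, and one further vertex
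$\lambda^+$ for each $x$-literal $\lambda$. Player~1 owns the AND nodes and
player~2 owns all other vertices. Each AND or OR node has edges to its inputs.
Each literal and each vertex $\lambda^+$ has an edge to $o$, and each
$x$-literal $\lambda$ has an edge to $\lambda^+$. For every assignment $y$, the
assumption $L_y$ consists of the $y$-literals that are true under $y$ and of
all vertices $\lambda^+$. For every assignment $x$, the guarantee $U_x$
consists of the vertices $\lambda^+$ such that $\lambda$ is false under $x$.
\end{reduction}

\begin{lemma}\label{lem:red}
In the game of Reduction~\ref{red}, player~2 wins from $o$ if and only if
$\exists x\,\forall y\;C(x,y)=1$.
\end{lemma}

\begin{proof}
Every play returns to $o$ infinitely often, which divides it into rounds.
Suppose that $x$ satisfies $C(x,y)=1$ for all $y$. Player~2 goes through the
assignments $y$ cyclically, one per round, and keeps the token on nodes that
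are true under $(x,y)$. The round then reaches a true literal. If this is a
$y$-literal, it lies in $L_y$. If it is an $x$-literal $\lambda$, he moves to
$\lambda^+\in L_y\setminus U_x$. Every $L_y$ is visited infinitely often and
$U_x$ is never visited, so he wins.

Conversely, suppose that each $x$ has an assignment $y(x)$ with $C(x,y(x))=0$.
Player~1 maintains a current assignment $x$ and keeps the token on nodes that
are false under $(x,y(x))$. After a round that visits $U_x$, she passes to the
next assignment in cyclic order. Each round reaches a false literal, so a round
that does not visit $U_x$ does not visit $L_{y(x)}$ either. Hence either every
$U_x$ is visited infinitely often, or some $L_y$ is visited only finitely
often. In both cases she wins.
\end{proof}

The game has $O(|C|)$ vertices and $k_1=k_2=2^{N/2}$, and it can be constructed
in $2^{N/2}\poly(|C|)$ time. Together with Lemma~\ref{lem:red} this proves
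Theorem~\ref{thm:lower}.

\section{Conclusion}

We showed that GR(1) games can be solved in
$O(k_1\cdot k_2\cdot n^2\log(2m/n))$ time, and that every fixed
$\omega$-regular objective can be solved in time nearly quadratic in the number
of vertices. Three questions remain open.
(1)~Can the logarithmic factor be removed, so that GR(1) games take
$O(k_1\cdot k_2\cdot n^2)$ time?
(2)~Is there a conditional lower bound of order $k_1\cdot k_2\cdot n^2$ when
all three parameters are polynomially related? Section~\ref{sec:lower} treats
the factors $(k_1+k_2)\cdot n^2$ and $k_1\cdot k_2$ only separately.
(3)~Can games on sparse graphs be solved in $O(n^{2-\varepsilon})$ time? To our
knowledge this is open already for a single B\"uchi objective.

\end{document}
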